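\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Nlc}{\operatorname{Nlc}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
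\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}{Set-up}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title[The McKernan--Prokhorov conjecture]{On the McKernan--Prokhorov conjecture for anti-nef generalized pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of McKernan and Prokhorov in every dimension: the rationally connected varieties $X$ of fixed dimension that carry an $\eps$-log canonical pair $(X,B)$ with $-(K_X+B)$ nef form a bounded family. This was known up to isomorphism in codimension one, by work of Birkar. The result holds for generalized pairs with arbitrary real coefficients. Moreover, every ample class is a positive combination of nef Cartier divisors of bounded degree with respect to a suitable bounded polarization. The proof uses Birkar's boundedness theorems and the recent local phase theorem of OpenAI, but not abundance. As applications we bound Cartier indices and construct $\eps$-log canonical generalized complements of bounded index.
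\end{abstract}

\maketitle

\section{Introduction}

The first question about a class of projective varieties is whether it fits into finitely many algebraic families. For Fano varieties of fixed dimension with $\eps$-log canonical singularities the answer is yes (\cite{Bir21}). It becomes no when $-K_X$ is only nef, as K3 surfaces show. McKernan and Prokhorov conjectured that rational connectedness restores boundedness: the rationally connected varieties $X$ of dimension $d$ with an $\eps$-log canonical pair $(X,B)$ such that $-(K_X+B)$ is nef should form a bounded family (\cite{MP04}). The surface case is due to Alexeev (\cite{Ale94}). After work on threefolds (\cite{CDHJS21, BDS24}), Birkar proved the following birational form of the conjecture.

\begin{thm}[{\cite[Theorem~1.6]{Bir23}}]\label{thm: codim one}
Fix a positive integer $d$ and a real number $\eps>0$. The rationally connected projective varieties $X$ of dimension $d$ that carry an $\eps$-log canonical pair $(X,B)$ with $-(K_X+B)$ nef form a bounded family up to isomorphism in codimension one.
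\end{thm}

\noindent A single such variety can have infinitely many small modifications, so Theorem~\ref{thm: codim one} bounds neither the degree of $X$ nor its Cartier index. For pairs with $K_X+B\equiv 0$, the small modifications are governed by the Morrison--Kawamata--Totaro cone conjecture. Assuming the existence of good minimal models, F.~Xu has recently proved that conjecture for rationally connected klt Calabi--Yau pairs, together with the log boundedness of such pairs of fixed dimension and index (\cite{Xu26}). For anti-nef pairs, however, both the cone conjecture and abundance are false. The blow-up of $\PP^2$ at nine very general points has infinitely many $(-1)$-curves and no nontrivial automorphism, and its anticanonical divisor is nef but not semiample (see \cite{Tot10}).

In this paper we prove the conjecture in its original, biregular form. We work with the generalized pairs of Birkar--Zhang (\cite{BZ16}). They are the natural setting, since the canonical bundle formula equips the image of an anti-nef pair with a numerically trivial generalized pair, as shown by Han--Liu (\cite[Theorem~5.2]{HL21}).

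\begin{thm}\label{thm: main}
Fix a positive integer $d$ and a real number $\eps>0$. There is a positive integer $r$ with the following property. Let $(X,B+\bfM)$ be a projective generalized pair of dimension $d$ such that
\begin{itemize}[leftmargin=*]
\item $X$ is rationally connected;
\item $(X,B+\bfM)$ is $\eps$-log canonical;
\item $-(K_X+B+\bfM_X)$ is nef.
\end{itemize}
Then for every ample $\RR$-divisor $L$ on $X$ there are a very ample divisor $H$ and nef Cartier divisors $N_1,\dots,N_k$ such that
\begin{enumerate}
\item $H^d\leq r$ and $k\leq r$;
\item every $H-N_j$ is ample, and $L\equiv\sum_j c_jN_j$ with $c_j>0$.
\end{enumerate}
In particular, the varieties $X$ form a bounded family.
\end{thm}

\noindent The case $\bfM=0$ of the last assertion is the McKernan--Prokhorov conjecture. There is no condition on the coefficients of $B$, and $\bfM$ need not be a positive combination of nef $\QQ$-Cartier b-divisors. Part (ii) is a uniform substitute for the cone conjecture, in which one changes the polarization instead of applying an automorphism; compare the generalised cone conjecture of \cite{LSX26}. It is needed for our induction on the dimension.

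The proof has three ingredients. First, we use a Fano type fibration, in the manner of \cite{DS21, BDS24, Bir23}, and keep track of the class $L$. This realizes $X$ as the ample model of a combination of bounded pseudo-effective divisors on a bounded variety (Lemma~\ref{lem: reduction}). Second, we show that on a fixed variety finitely many minimal models suffice for all such combinations (Proposition~\ref{prop: polytope}). We need this on the generic fibre of a family, where no generalized pair is available a priori, because the given data $B$ and $\bfM$ on the closed fibres are unbounded. Third, nefness is not an open condition in general, so the minimal models of the generic fibre might fail to specialize. We use subadjunction to show that in our situation nefness can be tested on subvarieties of bounded degree (Lemma~\ref{lem: nef test}).

The second step depends on the local phase theorem from the recent preprint \cite{OAI26}, which is stated below as Theorem~\ref{thm: phase} and is used exactly once. In \cite{OAI26} and \cite{HW26} it bounds the index of a rational log canonical divisor along a minimal model program. We adapt that argument to several divisors with irrational weights, which need not be log canonical divisors.

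In Section~\ref{sec: applications} we deduce bounds for the Cartier indices and the topology of these varieties. We also show that the generalized pair in Theorem~\ref{thm: main} can be replaced by a Calabi--Yau one of bounded index, with the same $\eps$.

\medskip

\noindent{\bf Notation and Conventions.} The ground field is $\CC$. Except for germs, subvarieties and families, varieties are normal and projective. Boundaries are effective $\RR$-divisors, and we always take $0<\eps\leq 1$. We write $N^1(X)$ for the real N\'eron--Severi space, and closeness of divisors refers to their classes in it. A set of $d$-dimensional varieties is \emph{bounded} if each member has a very ample divisor $H$ with $H^d$ below a fixed number. We follow \cite{KM98, BCHM10} for the minimal model program (MMP), and \cite{Laz04, Fuj17} for multiplier ideals and vanishing theorems.

\section{Preliminary}

\subsection{Divisors}
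A \emph{valuation} of $X$ means $v=c\ord_E$, where $E$ is a prime divisor over $X$ and $c>0$. It is \emph{integral} if $c\in\ZZ$. The log discrepancy with respect to a pair $(X,\Delta)$ is denoted by $A_{X,\Delta}(v)=cA_{X,\Delta}(E)$.

For a big $\RR$-Cartier divisor $D$ put $\sigma_v(D)=\inf\{v(G)\mid 0\leq G\equiv D\}$. For a pseudo-effective one put $\sigma_v(D)=\lim_{\lambda\downarrow 0}\sigma_v(D+\lambda H)$ with $H$ ample. We use the following facts (\cite[Chapter~III]{Nak04}, \cite{ELMNP06}). The function $\sigma_v$ is homogeneous and convex. The divisor $D$ is nef if and only if $\sigma_v(D)=0$ for all $v$. Only finitely many prime divisors $E$ on $X$ have $\sigma_E(D)>0$. If $p$ is a birational morphism onto $X$ and $F\geq 0$ is $p$-exceptional and $\RR$-Cartier, then
\begin{equation}\label{eq: sigma}
\sigma_v(p^*D+F)=\sigma_v(D)+v(F).
\end{equation}

A \emph{birational contraction} $X\dashrightarrow Y$ is a birational map whose inverse contracts no divisor. We write $D_Y$ for the pushforward of $D$. If $D$ and $D_Y$ are $\RR$-Cartier, we put
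\[
e_Y(v;D)=v(D)-v(D_Y)=v(p^*D-q^*D_Y),
\]
where $p$ and $q$ are the morphisms from a common resolution to $X$ and $Y$.

\begin{defn}
We call $Y$ a \emph{nef model} of $D$ if $D_Y$ is $\RR$-Cartier and nef, and $e_Y(E;D)\geq 0$ for every prime divisor $E$ on $X$. If $X$ and $Y$ are $\QQ$-factorial, then $\cN(Y)\subset N^1(X)$ denotes the convex cone of classes that have $Y$ as a nef model.
\end{defn}

\begin{lem}\label{lem: nef model}
Let $X\dashrightarrow Y$ be a birational contraction and $D$ a pseudo-effective $\RR$-Cartier divisor on $X$.
\begin{enumerate}
\item If $Y$ is a nef model of $D$, then $e_Y(v;D)=\sigma_v(D)$ for all $v$. Hence the transforms of $D$ on two nef models have the same pullback to a common resolution.
\item If $X$ and $Y$ are $\QQ$-factorial, then $e_Y(v;\cdot)$ is a linear form on $N^1(X)$ and $e_Y(v;D)\leq\sigma_v(D)$. Equality holds for all $v$ if and only if $D\in\cN(Y)$.
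\item If $X$ is smooth and $Y$ is $\QQ$-factorial, then, given a norm on $N^1(X)$, there is a constant $C_Y$ with $|e_Y(v;P)|\leq C_Y\|P\|A_X(v)$ for all $v$ and all $P\in N^1(X)$.
\end{enumerate}
\end{lem}
\begin{proof}
The divisor $F=p^*D-q^*D_Y$ is $q$-exceptional. If $Y$ is a nef model, then $F\geq 0$ by the Negativity Lemma for $p$, and \eqref{eq: sigma} gives (i).

In (ii), the Negativity Lemma for $q$ shows that $F$ depends only on the class of $D$. For $G\geq 0$ we have $e_Y(v;G)\leq v(G)$, which gives the inequality. If equality holds for all $v$, then $F\geq 0$, and $\sigma_v(D_Y)=0$ for all $v$ by \eqref{eq: sigma}. Thus $D_Y$ is nef.

For (iii) it suffices to treat a basis of $N^1(X)$. For a fixed $P$ there is $G\geq 0$ on $X$ with $\pm(p^*P-q^*P_Y)\leq p^*G$, and $v(G)\leq A_X(v)/\operatorname{lct}(X;G)$.
\end{proof}

The next lemma follows \cite[Section~3]{OAI26}. The proof of (iii) is the one in \cite[Section~3]{HW26}.

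\begin{lem}\label{lem: ideals}
Let $D$ be a pseudo-effective $\RR$-divisor on a smooth variety $V$.
\begin{enumerate}
\item For every $m\geq 1$ there is a nonzero ideal $\cJ_m$ such that, for all nef $P$ sufficiently close to $0$ and all $v$,
\[
v(\cJ_m)\leq m\sigma_v(D+P)\leq m\sigma_v(D)\leq v(\cJ_m)+A_V(v).
\]
In particular, $\sigma_v(D)/A_V(v)$ is bounded.
\item For every $m\geq 1$ there are effective $\QQ$-divisors $G$ arbitrarily close to $D$ such that $v(G)\leq\sigma_v(D)+A_V(v)/m$ for all $v$.
\item There is a countable set $\Sigma\subset\RR$ that contains the limit of every convergent sequence $\sigma_{v_i}(D)$ in which the $v_i$ are integral and $A_V(v_i)$ is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
Choose big $\QQ$-divisors $D_l\to D$ with $D_l-D_{l+1}$ ample. The asymptotic multiplier ideals $\cJ(m\|D_l\|)$ decrease with $l$. By Nadel vanishing and Castelnuovo--Mumford regularity, their twists by one fixed line bundle are globally generated. So they are equal to a fixed ideal $\cJ_m$ for $l\geq l_0$. For such $l$, subadditivity gives $v(\cJ_m)\leq m\sigma_v(D_l)$. Moreover, $\cJ_m=\cJ(mG_l)$ for a suitable $0\leq G_l\sim_\QQ D_l$, so
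\[
m\sigma_v(D_l)\leq mv(G_l)\leq v(\cJ_m)+A_V(v).
\]
We have $\sigma_v(D_l)\to\sigma_v(D)$, and $\sigma_v(D_{l_0})\leq\sigma_v(D+P)$ as soon as $D_{l_0}-D-P$ is ample. This proves (i) and (ii).

(iii) Fix a tower of smooth birational models $V\leftarrow V_1\leftarrow V_2\leftarrow\cdots$ such that $\cJ_m\cO_{V_m}$ is invertible. Suppose that $A_V(v_i)\leq C$ and $\sigma_{v_i}(D)\to x$. The integers $v_i(K_{V_m/V})$ lie in $[0,C]$ and are nondecreasing in $m$. After passing to a diagonal subsequence, there is thus an $M$ such that, for each $m\geq M$, we have $v_i(K_{V_m/V_M})=0$ for $i\gg 0$. Then $V_m\to V_M$ is an isomorphism at the centre of $v_i$, so
\[
v_i(\cJ_m)=\sum_{Q\subset V_M}\ord_Q(\cJ_m)\,v_i(Q).
\]
By (i), only the finitely many prime divisors $Q\subset V_M$ with $\sigma_Q(D)>0$ contribute. For these the integers $v_i(Q)$ are bounded, and we may assume that they are constants $n_Q$. Letting $i\to\infty$ and then $m\to\infty$ in (i), we find $x=\sum_Q n_Q\sigma_Q(D)$. There are only countably many numbers of this form.
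\end{proof}

\subsection{Generalized pairs}
A \emph{generalized pair} $(X,B+\bfM)$ consists of a variety $X$, an $\RR$-divisor $B\geq 0$, and a b-divisor $\bfM$ that descends to a nef $\RR$-divisor on some resolution $\rho\colon\widetilde X\to X$, such that $K_X+B+\bfM_X$ is $\RR$-Cartier. Its log discrepancies are those of the sub-pair $(\widetilde X,\widetilde B)$ defined by $K_{\widetilde X}+\widetilde B+\bfM_{\widetilde X}=\rho^*(K_X+B+\bfM_X)$. It is \emph{$\eps$-log canonical} ($\eps$-lc) if every prime divisor over $X$ has log discrepancy at least $\eps$. The non-klt and non-lc loci are denoted by $\Nklt$ and $\Nlc$. An \emph{lc centre} is the centre of a divisor of log discrepancy $0$, provided it is not contained in $\Nlc$.

\begin{lem}\label{lem: perturb}
Let $(X,B+\bfM)$ be a generalized pair and $H$ an ample $\RR$-divisor. There is a pair $(X,\Delta)$ with $K_X+\Delta\sim_\RR K_X+B+\bfM_X+H$ and $\Nklt(X,\Delta)\subset\Nklt(X,B+\bfM)$. If $(X,B+\bfM)$ is $\eps$-lc and $\eps'<\eps$, then $(X,\Delta)$ can be chosen $\eps'$-lc.
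\end{lem}
\begin{proof}
The divisor $\bfM_{\widetilde X}+\rho^*H$ is nef and big. Hence there is $E\geq 0$ such that it is $\RR$-linearly equivalent to $H_l+E/l$ with $H_l$ ample, for all $l\gg 0$. Take $l$ large and $H_l\geq 0$ general with small coefficients, and put $\Delta=\rho_*(\widetilde B+E/l+H_l)$.
\end{proof}

We need subadjunction for pairs that are not log canonical; compare \cite[Theorem~5.1]{HL21}.

\begin{thm}[{\cite[Theorem~1.1]{FH23}}]\label{thm: subadj}
Let $(X,\Delta)$ be a pair, $S$ an lc centre, and $\nu\colon S^\nu\to X$ the normalization of $S$. There is a generalized pair $(S^\nu,B+\bfM)$ with $K_{S^\nu}+B+\bfM_{S^\nu}\sim_\RR\nu^*(K_X+\Delta)$ whose non-klt locus maps into the union of $\Nlc(X,\Delta)$ and the lc centres strictly contained in $S$.
\end{thm}

In \cite{FH23} the non-klt locus is described through the intersections of $S$ with the lc centres that do not contain it. Away from $\Nlc(X,\Delta)$ these intersections are unions of lc centres (\cite[Theorem~9.1]{Fuj11}), which gives the form above.

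\subsection{Boundedness theorems and the phase theorem}

\begin{thm}[Birkar]\label{thm: birkar}
Fix $d$, $r$ and $\eps$. There are positive numbers $t$, $r'$ and $\delta$, the last independent of $r$, such that the following holds for every $\eps$-lc pair $(X,\Delta)$ of dimension $d$ with $K_X$ $\QQ$-Cartier.
\begin{enumerate}
\item \textup{(\cite[Theorem~1.8]{Bir21})} Let $H$ be very ample with $H^d\leq r$, and let $G\geq 0$ be $\RR$-Cartier. If $H-\Delta$ and $H-G$ are pseudo-effective, then $t\,v(G)\leq A_{X,\Delta}(v)$ for all $v$.
\item \textup{(\cite[Theorem~1.1]{Bir23})} Let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$. If $\Delta$ is a $\QQ$-divisor and $K_X+\Delta\sim_\QQ f^*P$, then there is a $\delta$-lc generalized pair $(Z,B+\bfM)$ with $K_Z+B+\bfM_Z\sim_\QQ P$.
\item \textup{(\cite[Theorems~1.2 and 1.3]{Bir24})} Let $f\colon X\to Z$ be a contraction, possibly birational, with $-K_X$ big over $Z$ and $K_X+\Delta\sim_\RR f^*P$. Let $H_Z$ be very ample with $H_Z^{\dim Z}\leq r$ and $H_Z-P$ ample. Then there is a very ample divisor $H$ on $X$ with $H^d\leq r'$ and $H-f^*H_Z$ ample.
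\end{enumerate}
\end{thm}

To get (iii) in this form, apply the log boundedness in \cite{Bir24} to $(X,\Delta+G/2)$ with $G\in|f^*H_Z|$ general. It gives a very ample $H_0$ with $H_0^d$ and $G\cdot H_0^{d-1}$ bounded. Then $H=H_0+G$ has bounded volume by the Hodge index inequalities.

\begin{thm}[{\cite[Theorem~1.2]{HJ25}}]\label{thm: index}
For a bounded set of varieties, each underlying some klt pair, there is a positive integer $n$ such that $nD$ is Cartier for every $\QQ$-Cartier Weil divisor $D$ on any of them.
\end{thm}

\begin{thm}[{Phase theorem, \cite[Theorem~3.1]{OAI26}; see also \cite[Theorem~4.1]{HW26}}]\label{thm: phase}
Let $(U_i,o_i)$ be a sequence of Gorenstein klt germs of fixed dimension $d\geq 2$, with $o_i$ closed. Suppose that a finite cyclic group acts on an affine representative of each germ, fixes $o_i$, and admits a semi-invariant generator of the canonical sheaf near $o_i$. Let $\gamma_i$ be an element of this group. After passing to a subsequence, there are a constant $C$, a positive integer $\ell$, and divisorial valuations $w_i$ centred at $o_i$ such that $A_{U_i}(w_i)\leq C$ and
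\[
w_i(h)\equiv\ell\theta \pmod\ZZ
\]
for every nonzero rational semi-invariant function $h$ with $\gamma_i^*h=e^{2\pi\sqrt{-1}\theta}h$.
\end{thm}

\subsection{Varieties that are almost log Calabi--Yau}
We prove Theorem~\ref{thm: main} for a class of varieties that behaves well under passage to a generic fibre. It is a variant of the potentially klt varieties of \cite{CP16}.

\begin{defn}
Let $\cR(d,\eps)$ be the set of rationally connected varieties $X$ of dimension $d$ with the following property: for every $\eps'\in(0,\eps)$ and every ample $\RR$-divisor $H$, there is an $\eps'$-lc pair $(X,\Delta)$ with $K_X+\Delta\equiv H$.
\end{defn}

Such a variety has rational singularities and $H^1(X,\cO_X)=0$. So numerical and $\RR$-linear equivalence agree on it. By Lemma~\ref{lem: perturb}, a rationally connected $X$ lies in $\cR(d,\eps)$ if, for each $\eps'<\eps$, it carries $\eps'$-lc generalized pairs with $K_X+B+\bfM_X$ arbitrarily close to $0$. Recall that a contraction $f\colon X\to Z$ is \emph{of Fano type} if there is a klt pair $(X,G)$ with $-(K_X+G)$ ample over $Z$.

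\begin{lem}\label{lem: closure}
Let $X\in\cR(d,\eps)$.
\begin{enumerate}
\item A small $\QQ$-factorialization $X_1$ of $X$ lies in $\cR(d,\eps)$, and so does a $\QQ$-factorial terminalization of $X_1$.
\item Suppose that $X$ is $\QQ$-factorial. Let $X\dashrightarrow Y$ be a birational contraction such that $H_Y$ is $\QQ$-Cartier for some ample divisor $H$ on $X$. Then $Y\in\cR(d,\eps)$.
\item Suppose that $X$ is $\QQ$-factorial and $f\colon X\to Z$ is of Fano type. There are $\frac{\eps}{2}$-lc pairs $(X,\Delta)$ with $K_X+\Delta\sim_\QQ f^*P$ and $P$ arbitrarily close to $0$. Moreover, $Z\in\cR(\dim Z,\delta)$, where $\delta$ depends only on $d$ and $\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Every extracted divisor has $A_{X,\Delta}(E)\leq A_{X_1}(E)\leq 1$ for every pair $(X,\Delta)$. So the crepant pullback of $\Delta$ is effective.

(ii) Let $(X,\Delta)$ be $\eps'$-lc with $K_X+\Delta\sim_\RR\lambda H$, where $0<\lambda\leq 1$. Then $K_Y+\Delta_Y\sim_\RR\lambda H_Y$ and
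\begin{equation}\label{eq: discrepancy}
A_{Y,\Delta_Y}(v)=A_{X,\Delta}(v)+\lambda e_Y(v;H).
\end{equation}
By the Negativity Lemma, $0\leq q^*H_Y-p^*H\leq p^*G$ for some fixed $G\geq 0$ on $X$. Theorem~\ref{thm: birkar}~(i) gives $t>0$, independent of $\lambda$, such that
\begin{equation}\label{eq: discrepancy 2}
(1-\lambda/t)A_{X,\Delta}(v)\leq A_{Y,\Delta_Y}(v)\leq A_{X,\Delta}(v).
\end{equation}
Now let $\lambda\to 0$.

(iii) Take $G$ as in the definition of Fano type, and an ample $H_Z$ such that $H=f^*H_Z-(K_X+G)$ is ample. For small $\eta>0$, choose a $\frac{3\eps}{4}$-lc pair $(X,\Delta_0)$ with $(1-\eta)(K_X+\Delta_0)\sim_\RR\eta H$. Then $\Delta=(1-\eta)\Delta_0+\eta G$ gives a $\frac{2\eps}{3}$-lc pair with $K_X+\Delta\sim_\RR\eta f^*H_Z$. By \cite[Lemma~4.1]{HL21}, an arbitrarily small change of its coefficients makes $\Delta$ rational with $K_X+\Delta\sim_{\QQ,f}0$. The last assertion now follows from Theorem~\ref{thm: birkar}~(ii).
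\end{proof}

\begin{lem}\label{lem: big}
Let $X\in\cR(d,\eps)$ with $K_X$ $\QQ$-Cartier, and fix a bounded subset of $N^1(X)$. There is $\eta\in(0,1)$ such that every big class $L$ in this subset satisfies $\eta L\equiv K_X+\Gamma$ for some klt pair $(X,\Gamma)$ with $\Gamma$ big.
\end{lem}
\begin{proof}
Write $L\equiv H+G$, where $H$ is a small ample class and $G\geq 0$ is big. Choose an $\frac{\eps}{2}$-lc pair $(X,\Delta)$ with $K_X+\Delta\equiv\eta H$, and put $\Gamma=\Delta+\eta G$. The classes of $\Delta$ and $G$ are bounded independently of $L$ and $\eta$. By Theorem~\ref{thm: birkar}~(i), $(X,\Gamma)$ is klt if $\eta<t$.
\end{proof}

If $X$ is also $\QQ$-factorial, it follows from \cite{BCHM10} that for every big $L$ some $L$-MMP terminates. It ends with a $\QQ$-factorial nef model $Y$ such that $e_Y(E;L)>0$ for every contracted prime divisor $E$.

\section{Shokurov type polytopes of pseudo-effective divisors}\label{sec: polytope}

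In this section we establish a version of Shokurov's geography of log models (\cite{Sho96}) on a fixed variety in $\cR(d,\eps)$. The point is that it holds up to the boundary of the pseudo-effective cone. The use of extremal curves follows \cite[Section~3]{Bir11} and \cite[Section~3]{HL21}.

\begin{setup}\label{su}
Let $X\in\cR(d,\eps)$ be $\QQ$-factorial, with $d\geq 2$. Fix an ample divisor $H$ on $X$ and a resolution $V\to X$. We identify divisors on $X$ with their pullbacks to $V$, and we write $A(v)=A_V(v)$. A \emph{model} means a birational contraction $X\dashrightarrow Y$ with $Y$ $\QQ$-factorial. An \emph{extremal curve} in an extremal ray $R$ of $\NE(Y)$ is a curve in $R$ of minimal degree with respect to an ample divisor.
\end{setup}

\begin{prop}\label{prop: polytope}
In Set-up~\ref{su}, let $\Pi\subset N^1(X)$ be a cone generated by finitely many pseudo-effective $\QQ$-divisors. Then $\Pi$ is a finite union of rational polyhedral cones, each contained in $\cN(Y)$ for some model $Y$.
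\end{prop}

We prove the proposition after three lemmas. The first gives estimates that are uniform over all models.

\begin{lem}\label{lem: length}
In Set-up~\ref{su}, there are constants $\kappa,b>0$ such that the following holds for every model $Y$.
\begin{enumerate}
\item $A_Y(v)\geq\kappa A(v)$ for all $v$.
\item Let $P$ be pseudo-effective on $X$, and let $\mu>0$ satisfy $\sigma_v(P)-e_Y(v;P)\leq\mu A(v)$ for all $v$. Then every $P_Y$-negative extremal ray of $\NE(Y)$ contains an extremal curve $C$, and $P_Y\cdot C\geq-b\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
For $0<\lambda\leq 1$ choose an $\frac{\eps}{2}$-lc pair $(X,\Delta_\lambda)$ with $K_X+\Delta_\lambda\equiv\lambda H$. Choose $G_0\geq 0$ on $X$ whose pullback is at least $-K_{V/X}$. Then
\[
A(v)\leq A_{X,\Delta_\lambda}(v)+v(\Delta_\lambda)+v(G_0).
\]
By Theorem~\ref{thm: birkar}~(i), there is thus $\kappa>0$, independent of $\lambda$, with $A_{X,\Delta_\lambda}(v)\geq\kappa A(v)$. By \eqref{eq: discrepancy} and Lemma~\ref{lem: nef model}~(iii),
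\[
A_Y(v)\geq A_{Y,\Delta_{\lambda,Y}}(v)\geq(\kappa-\lambda C_Y\|H\|)A(v).
\]
Letting $\lambda\to 0$ gives (i).

For (ii), Lemma~\ref{lem: ideals}~(ii) provides divisors $G\geq 0$ on $V$, arbitrarily close to $P$, with $v(G)\leq\sigma_v(P)+\mu A(v)/2$. If $G$ is close enough to $P$, then Lemma~\ref{lem: nef model}~(iii) gives
\[
v(G_Y)=v(G)-e_Y(v;P)-e_Y(v;G-P)\leq 2\mu A(v).
\]
Put $s=\kappa/(8\mu)$. For small $\lambda$ the pair $(Y,\Delta_{\lambda,Y}+sG_Y)$ is klt, and its log canonical class tends to $sP_Y$ as $\lambda\to 0$ and $G\to P$. So it is eventually negative on the given ray. By \cite{Kaw91} the ray contains curves, and an extremal curve $C$ in it satisfies $(K_Y+\Delta_{\lambda,Y}+sG_Y)\cdot C\geq-2d$. In the limit, $sP_Y\cdot C\geq-2d$. We can take $b=16d/\kappa$.
\end{proof}

Let $D_1,\dots,D_k$ be Weil divisors on a $\QQ$-factorial variety $Y$, and let $y\in Y$ be a closed point. We define their \emph{group of phases} at $y$ as
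\[
\Big\{\theta\in(\RR/\ZZ)^k\ \Big|\ \sum_j m_j\theta_j=0\text{ whenever }m\in\ZZ^k\text{ and }\sum_j m_jD_j\text{ is Cartier at }y\Big\}.
\]
It is dual to the subgroup of $\operatorname{Cl}(\cO_{Y,y})$ generated by the $D_j$. In particular it is finite, and its order is a multiple of the Cartier index of each $D_j$ at $y$.

\begin{lem}\label{lem: phases}
Let $Y_i$ be a sequence of $\QQ$-factorial klt varieties of dimension $d\geq 2$, with closed points $y_i$ and Weil divisors $D_{i1},\dots,D_{ik}$. Let $\theta_i$ be an element of their group of phases at $y_i$. After passing to a subsequence, there are a positive integer $\ell$ and integral valuations $v_i$ of $Y_i$ such that $A_{Y_i}(v_i)$ is bounded and $v_i(D_{ij})\equiv\ell\theta_{ij}\pmod\ZZ$ for all $i$ and $j$.
\end{lem}
\begin{proof}
Drop the index $i$ for the moment. Let $\Lambda\subset\operatorname{Cl}(\cO_{Y,y})$ be generated by $K_Y$ and the $D_j$. Write it as a direct sum of cyclic groups of orders $n_a$, generated by divisors $P_a$. Replace $Y$ by a small affine neighbourhood of $y$, so that $n_aP_a=\operatorname{div}(g_a)$. Let $\pi\colon U\to Y$ be the normalization in the field generated by the $g_a^{1/n_a}$. By Kummer theory, $\pi$ is Galois with group $\operatorname{Hom}(\Lambda,\RR/\ZZ)$, and it is \'etale in codimension one. If the class of a divisor $P$ lies in $\Lambda$, then near $\pi^{-1}(y)$ we have $\pi^*P=\operatorname{div}(z_P)$, where $z_P$ is a rational semi-invariant with character $[P]$.

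There is only one point $o$ over $y$. Otherwise some regular semi-invariant $u$ with a nontrivial character $[P]$ would vanish nowhere on the fibre. Then $z_P/u$ would be an invariant local equation for $P$, which is impossible. The germ $(U,o)$ is klt. It is Gorenstein, with semi-invariant canonical generator $\pi^*\omega/z_{K_Y}$, where $K_Y=\operatorname{div}(\omega)$.

The element $\theta$ extends to a character of $\Lambda$. This gives an element $\gamma$ of the Galois group with $\gamma^*z_{D_j}=e^{2\pi\sqrt{-1}\theta_j}z_{D_j}$. Apply Theorem~\ref{thm: phase} to the groups $\langle\gamma_i\rangle$, and let $v_i$ be the restriction of $w_i$ to $\CC(Y_i)$. Then $v_i$ is integral, $A_{Y_i}(v_i)=A_{U_i}(w_i)$ by \cite[5.20]{KM98}, and $v_i(D_{ij})=w_i(z_{D_{ij}})$.
\end{proof}

\begin{lem}\label{lem: key}
In the situation of Proposition~\ref{prop: polytope}, let $0\neq D\in\Pi$. There is a model $Y$ such that $D$ is a positive combination of rational classes in $\cN(Y)$, and $e_Y(E;D)>0$ for every prime divisor $E$ contracted by $X\dashrightarrow Y$.
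\end{lem}
\begin{proof}
Intersect $\Pi$ with the smallest rational subspace containing $D$. The class $D$ lies in the interior of this intersection, since the faces are rational. So we can write $D=\sum_{j=1}^kc_jD_j$, where the $D_j$ are pseudo-effective Cartier divisors and the $c_j>0$ are linearly independent over $\QQ$.

\medskip
\noindent\emph{Step 1. Approximate models.}
Let $Y_i$ be the result of an MMP for the big class $D+H/i$. Write $e_i=e_{Y_i}$, and let $D_{ij}$ be the transform of $D_j$ on $Y_i$. Since $e_i(v;H)\leq\sigma_v(H)=0$, Lemma~\ref{lem: nef model} gives
\[
0\leq\sigma_v(D+H/i)=e_i(v;D+H/i)\leq e_i(v;D)\leq\sigma_v(D).
\]
In particular, $e_i(E;D)>0$ for the contracted divisors $E$. By Lemma~\ref{lem: ideals}~(i), there are positive numbers $\delta_i\to 0$ such that
\begin{equation}\label{eq: close}
0\leq\sigma_v(D)-e_i(v;D)\leq\delta_iA(v)\quad\text{for all }v.
\end{equation}
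Each $e_i(v;D_j)\leq\sigma_v(D_j)$ is at most a constant times $A(v)$, and $\sum_jc_je_i(v;D_j)\geq 0$. Hence there is a constant $C_0>0$ with
\begin{equation}\label{eq: slopes}
-C_0A(v)\leq e_i(v;D_j)\leq\sigma_v(D_j)\leq C_0A(v)\quad\text{for all }i,j,v.
\end{equation}

\medskip
\noindent\emph{Step 2. There is $n\geq 1$ such that all the $nD_{ij}$ are Cartier.}
Suppose not. After passing to a subsequence, there are points $y_i\in Y_i$ at which the groups of phases $\Phi_i$ of $D_{i1},\dots,D_{ik}$ have orders tending to infinity. We may assume that $\Phi_i$ converges in the Hausdorff metric to a closed subgroup $\Phi\subset(\RR/\ZZ)^k$. The $\Phi_i$ contain nonzero elements tending to $0$, and their multiples show that $\Phi$ has positive dimension. So $\Phi$ contains the image of a line $\RR u$ with $0\neq u\in\ZZ^k$.

Let $\tau$ be any real number, and choose $\theta_i\in\Phi_i$ converging to $\tau u$. Lemma~\ref{lem: phases} gives a subsequence, an integer $\ell\geq 1$, and integral valuations $v_i$. By Lemma~\ref{lem: length}~(i), $A(v_i)$ is bounded. Since $D_j$ is Cartier on $X$,
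\[
e_i(v_i;D_j)=v_i(D_j)-v_i(D_{ij})\equiv-\ell\theta_{ij}\pmod\ZZ.
\]
These numbers are bounded by \eqref{eq: slopes}. Along a further subsequence they converge to $m_j-\ell\tau u_j$ for some $m\in\ZZ^k$. By \eqref{eq: close}, we get
\[
\langle c,m\rangle-\ell\tau\langle c,u\rangle=\lim_i\sigma_{v_i}(D)\in\Sigma,
\]
where $\Sigma$ is the countable set of Lemma~\ref{lem: ideals}~(iii). The independence of the $c_j$ gives $\langle c,u\rangle\neq 0$. So only countably many $\tau$ satisfy such a relation for some $\ell$ and $m$. This is a contradiction, as $\tau$ was arbitrary.

\medskip
\noindent\emph{Step 3. Nefness near $D$.}
Let $c'\in\RR^k$ satisfy $c_j/2\leq c_j'\leq 2c_j$. Suppose that $\sum_jc_j'D_{ij}$ is negative on an extremal ray of $\NE(Y_i)$. Then some $D_{ij}$ is negative on it. By Lemma~\ref{lem: length}~(ii) and \eqref{eq: slopes}, the ray contains an extremal curve $C$, and $x_j:=D_{ij}\cdot C\geq-2bC_0$ for every $j$. Since $\langle c',x\rangle<0$, the $x_j$ are also bounded above. By Step~2, $x$ lies in a finite set $\Xi\subset\frac1n\ZZ^k\setminus\{0\}$ that is independent of $i$ and $c'$.

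Choose $\alpha>0$ with $|\langle c,x\rangle|\geq\alpha$ for all $x\in\Xi$, and fix $i$ with $b\delta_i<\alpha$. For this $i$, Lemma~\ref{lem: length}~(ii) and \eqref{eq: close} give $\langle c,x\rangle\geq-b\delta_i$, hence $\langle c,x\rangle\geq\alpha$. As $\Xi$ is finite, this contradicts $\langle c',x\rangle<0$ when $c'$ is close to $c$.

So $\sum_jc_j'D_{ij}$ is nef for all $c'$ near $c$. The finitely many strict inequalities $e_i(E;D)>0$ also persist near $c$. Thus $\sum_jc_j'D_j\in\cN(Y_i)$ for all $c'$ near $c$, and we take $Y=Y_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: polytope}]
We show by induction on the dimension that every rational polytope $\cQ\subset\Pi\setminus\{0\}$ is covered by finitely many rational polyhedral cones, each contained in some $\cN(Y)$. This implies the proposition. Lemma~\ref{lem: key} settles dimension $0$. In general, by compactness, it is enough to cover a neighbourhood in $\cQ$ of a given $D\in\cQ$. Take $Y$ as in Lemma~\ref{lem: key}, and write $D=\sum_jc_jN_j$ with $c_j>0$, $N_j\in\cN(Y)$ and $N_{j,Y}$ Cartier.

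\medskip
\noindent{\bf Claim.} There is $t_0\in(0,1)$ such that, for every $P\in\cQ$ and every $v$, the function $\sigma_v$ is affine on the segment from $D$ to $(1-t_0)D+t_0P$.

\begin{proof}[Proof of the claim]
Put $P_\lambda=P+\lambda H$ for $0<\lambda\leq 1$. We have $Y\in\cR(d,\eps)$ by Lemma~\ref{lem: closure}~(ii). By Lemma~\ref{lem: big}, we can write $\eta P_{\lambda,Y}\equiv K_Y+\Gamma$ with $(Y,\Gamma)$ klt and with $\eta$ independent of $P$ and $\lambda$. Put $L=(1-t_0)D+t_0P_\lambda$ and $s=\eta(1-t_0)/t_0$, so that $L_Y$ is a positive multiple of $K_Y+\Gamma+sD_Y$. Choose $t_0$, independently of $P$ and $\lambda$, so small that $sc_j>2d$ for all $j$ and $e_Y(E;L)>0$ for all $E$ contracted by $X\dashrightarrow Y$.

Run a terminating MMP $Y\dashrightarrow Y'$ for the big class $L_Y$. As $D_Y$ is nef, the first ray is $(K_Y+\Gamma)$-negative. It contains a curve $C$ with $(K_Y+\Gamma)\cdot C\geq-2d$. Then $sD_Y\cdot C<2d$, which forces $N_{j,Y}\cdot C=0$ for all $j$. So after this step the $N_j$ are still nef and Cartier, and the pair is still klt. The argument therefore applies to every step. It follows that $Y'$ is a nef model of both $D$ and $L$. By Lemma~\ref{lem: nef model}, $\sigma_v$ is affine on the segment between them. Now let $\lambda\to 0$.
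\end{proof}

Let $\cU\subset(1-\frac{t_0}{2})D+\frac{t_0}{2}\cQ$ be a rational polytope that is a neighbourhood of $D$ in $\cQ$. Suppose that a model $Y'$ is a nef model of some $D'\in\cU$. The nonnegative function $\sigma_v-e_{Y'}(v;\cdot)$ vanishes at $D'$. If $D'\neq D$, it is affine on a segment that starts at $D$ and has $D'$ in its interior. In either case it vanishes at $D$. It is linear on the cone spanned by the $N_j$, so it vanishes at each $N_j$. By Lemma~\ref{lem: nef model}~(ii), $N_j\in\cN(Y')$ for all $j$.

By induction, the proper faces of $\cU$ are covered by finitely many rational polyhedral cones $\cC_a\subset\cN(Y_a)$, and we may assume that each of them meets $\cU$. By the previous paragraph, the cone generated by $\cC_a$ and the $N_j$ still lies in $\cN(Y_a)$. These cones cover $\cU$, because every point of $\cU$ lies on a segment from $D$ to a proper face.
\end{proof}

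\section{The boundedness theorem}\label{sec: bounded}

We say that a variety $X$ with an ample $\RR$-divisor $L$ is \emph{$r$-bounded} if there are divisors $H,N_1,\dots,N_k$ as in Theorem~\ref{thm: main}. This section proves the following statement.

\begin{thm}\label{thm: R}
For all $d$ and $\eps$ there is $r$ such that $(X,L)$ is $r$-bounded for every $X\in\cR(d,\eps)$ and every ample $\RR$-divisor $L$ on $X$.
\end{thm}

We first move the problem to a bounded birational model.

\begin{lem}\label{lem: reduction}
Let $d\geq 2$, and assume Theorem~\ref{thm: R} in dimensions less than $d$. There is $r_1=r_1(d,\eps)$ with the following property. For $X\in\cR(d,\eps)$ and $L$ ample on $X$, there are a $\QQ$-factorial $W\in\cR(d,\eps)$, a birational contraction $W\dashrightarrow X$, a very ample divisor $H$ on $W$, and pseudo-effective Weil divisors $D_1,\dots,D_k$ on $W$ such that
\begin{enumerate}
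\item $H^d\leq r_1$, $k\leq r_1$, and each $D_j$ is a difference of effective Weil divisors of $H$-degree at most $r_1$;
\item for some $c_j\geq 0$, $X$ is a nef model of $\sum_jc_jD_j$, and $\sum_jc_jD_{j,X}\sim_\RR L$.
\end{enumerate}
\end{lem}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $d$ and $\eps$. Let $X'\to X$ be the $\QQ$-factorial terminal model from Lemma~\ref{lem: closure}~(i), and let $L'$ be the pullback of $L$. Since $X'$ is terminal and uniruled, $K_{X'}$ is not pseudo-effective. So there is $\tau>0$ such that
\[
P=L'+\tau K_{X'}
\]
is pseudo-effective and not big. Write $\eta L'\equiv K_{X'}+\Gamma$ as in Lemma~\ref{lem: big}. For a suitable $\theta\in(0,1)$, the class $K_{X'}+\theta\Gamma\equiv(1-\theta)K_{X'}+\theta\eta L'$ is a positive multiple of $P$. By \cite{BCHM10}, an MMP for it gives
\[
X'\dashrightarrow Y\xrightarrow{\ f\ }Z,\qquad P_Y\equiv f^*L_Z,
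\]
where $f$ is a contraction, $L_Z$ is ample and $\dim Z<d$. As $\Gamma$ is big, $f$ is of Fano type.

By Lemma~\ref{lem: closure}, $Y\in\cR(d,\eps)$ and $Z\in\cR(\dim Z,\delta)$. By assumption, $L_Z\equiv\sum_j a_jN_j$ with $a_j>0$ and boundedly many nef Cartier divisors $N_j$, where $H_Z-N_j$ is ample for a very ample $H_Z$ of bounded volume. (The sum is empty if $Z$ is a point.) By Lemma~\ref{lem: closure}~(iii) and Theorem~\ref{thm: birkar}~(iii), there is a very ample $H_1$ on $Y$ of bounded volume with $H_1-f^*H_Z$ ample.

Let $E_1,\dots,E_m$ be the divisors contracted by $X'\dashrightarrow Y$. By \eqref{eq: discrepancy 2}, there is an $\frac{\eps}{2}$-lc pair $(Y,\Delta_Y)$ such that $H_1-(K_Y+\Delta_Y)$ is ample and $A_{Y,\Delta_Y}(E_a)\leq 1$ for all $a$. By \cite[Corollary~1.4.3]{BCHM10}, there is a birational morphism $g\colon W\to Y$ from a $\QQ$-factorial variety whose exceptional divisors are exactly the $E_a$. Then $W$ is isomorphic to $X'$ in codimension one, so $W\in\cR(d,\eps)$. Apply Theorem~\ref{thm: birkar}~(iii) to $g$ and the crepant pullback of $(Y,\Delta_Y)$. We get a very ample $H$ on $W$ of bounded volume with $H-g^*H_1$ ample.

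The variety $X$ is a nef model of $L'_W$, and
\[
L'_W\sim_\RR\tau(-K_W)+\sum_ja_j\,g^*f^*N_j+\sum_ae_Y(E_a;P)\,E_a.
\]
The coefficients are positive, and the divisors $-K_W$, $g^*f^*N_j$ and $E_a$ are pseudo-effective. It remains to find representatives as in (i) in their linear equivalence classes.

The number $K_W\cdot H^{d-1}$ is bounded, by adjunction to a general curve section. Compose $g$ with a finite morphism $Y\to\PP^d$ given by sections of $H_1$. The ramification divisor $R\sim K_W+(d+1)g^*H_1$ is effective, has bounded degree, and contains every $E_a$. This bounds the number and the degrees of the $E_a$, and it gives $-K_W\sim(d+1)g^*H_1-R$. Finally, by Kawamata--Viehweg vanishing, $h^0(K_W+g^*f^*N_j+lH)$ is a polynomial of degree $d$ in $l$ for $l\geq 1$. It is nonzero for some $1\leq l\leq d+1$. The corresponding effective divisor has bounded degree, because $H-g^*f^*N_j$ is ample. This takes care of $g^*f^*N_j$.
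\end{proof}

The next lemma lets us transfer nefness from a generic fibre to closed fibres. Its Hilbert polynomial argument is borrowed from \cite{Kaw91}. A divisor is said to be pseudo-effective on a subvariety if its pullback to the normalization is.

\begin{lem}\label{lem: nef test}
For all $d$ and $r$ there is $r_2$ with the following property. Let $Y\in\cR(d,\eps)$ for some $\eps$, with $K_Y$ $\QQ$-Cartier. Let $H$ be very ample with $H^d\leq r$, and let $N$ be a Cartier divisor with $H-N$ ample. If $N$ is pseudo-effective on every positive-dimensional subvariety of $H$-degree at most $r_2$, then $N$ is nef.
\end{lem}
\begin{proof}
Suppose that $N$ is not nef. We look for a subvariety on which $N$ is not pseudo-effective, of degree bounded in terms of $d$ and $r$. We may assume that $N$ is pseudo-effective on $Y$. For small $\lambda>0$, the big class $N+\lambda H$ is negative on some extremal ray. By Lemma~\ref{lem: big}, $\eta(N+\lambda H)\equiv K_Y+\Gamma$ with $(Y,\Gamma)$ klt. So the ray has a contraction $f\colon Y\to Z$, and $-N$ is ample over $Z$.

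Consider pairs $(S,\Theta)$ with a finite morphism $S\to Y$, and numbers $a\in\ZZ_{>0}$ and $h$, such that
\begin{enumerate}[label=(\alph*)]
\item $S$ is not finite over $Z$, but $\Nklt(S,\Theta)$ is finite over $Z$;
\item $-(K_S+\Theta)$ is ample over $Z$;
\item $aH-(K_S+\Theta)$ is ample, and $H^{\dim S}\cdot S\leq h$.
\end{enumerate}
Here $H$ and $N$ also denote their pullbacks, and $f$ also denotes the map $S\to Z$. The pair $(Y,\Gamma)$ qualifies, with $a=2$ and $h=r$. Assume that $N$ is pseudo-effective on $S$. We will construct another such pair of smaller dimension, with
\[
a'=a+2d+5,\qquad h'=(a'+d)^dh.
\]
By (a), the dimension stays positive. So in fewer than $d$ steps we reach an $S$ on which $N$ is not pseudo-effective, and its image in $Y$ is the required subvariety.

Choose $0\leq G\sim_\QQ N+\lambda H$ on $S$, where $\lambda\in(0,1)$ is rational and so small that $-N-(d+2)\lambda H$ is ample over $Z$.

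\medskip
\noindent{\bf Claim.} $\Nklt(S,\Theta+(d+2)G)$ is not finite over $Z$.

\begin{proof}[Proof of the claim]
For $1\leq m\leq d+1$, the divisor $mN-(K_S+\Theta+(d+2)G)$ is ample over $Z$. If the claim fails, relative Nadel vanishing gives $R^jf_*\cO_S(mN)=0$ for $j>0$. Let $F$ be an irreducible component of a fibre, of the largest possible dimension $n\geq 1$. The functor $R^nf_*$ is right exact, so $H^n(F,mN)=0$. Let $\widetilde F$ be a resolution of $F$. The direct image of $\omega_{\widetilde F}$ embeds in the dualizing sheaf of $F$, so duality gives $H^0(\widetilde F,K_{\widetilde F}-mN)=0$. As $-N$ is nef and big on $\widetilde F$, Kawamata--Viehweg vanishing yields $\chi(K_{\widetilde F}-mN)=0$ for $1\leq m\leq d+1$. This is impossible for a polynomial of degree $n\leq d$.
\end{proof}

Let $s_0\in(0,d+2]$ be the smallest number such that $\Nklt(S,\Theta+s_0G)$ is not finite over $Z$. The locus $\Nlc(S,\Theta+s_0G)$ lies in $\Nklt(S,\Theta+sG)$ for some $s<s_0$, so it is finite over $Z$. Hence some lc centre of $(S,\Theta+s_0G)$ is not finite over $Z$. Let $S_1$ be minimal among these, and let $S'$ be its normalization. By Theorem~\ref{thm: subadj} and Lemma~\ref{lem: perturb}, for small $\mu>0$ there is a pair $(S',\Theta')$ with
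\[
K_{S'}+\Theta'\sim_\RR(K_S+\Theta+s_0G+\mu H)|_{S'}
\]
whose non-klt locus is finite over $Z$. Since $-G$ is ample over $Z$ and $2H-G$ is ample, this pair satisfies (a), (b) and the first part of (c), with $a'$ in place of $a$.

It remains to bound the degree of $S_1$. Choose $l\geq 2$ such that $\mathcal I_{S_1}\otimes\cO_S(lH)$ is globally generated, and let $G_1$ be the divisor of a general section. For $s<s_0$ close to $s_0$, put $\Theta_1=\Theta+sG+G_1/l$. An lc place of $(S,\Theta+s_0G)$ with centre $S_1$ has negative log discrepancy for $\Theta_1$. Together with Bertini's theorem, this gives
\[
\Nklt(S,\Theta_1)=S_1\cup\Nklt(S,\Theta+sG).
\]
The second set is finite over $Z$, so $S_1$ is an irreducible component of the union. The divisor $a'H-(K_S+\Theta_1)$ is ample. By Nadel vanishing and Castelnuovo--Mumford regularity, $\cJ(S,\Theta_1)\otimes\cO_S((a'+d)H)$ is globally generated. Thus $S_1$ is a component of the common zero set of sections of $(a'+d)H$. B\'ezout's theorem gives $H^{\dim S_1}\cdot S_1\leq h'$.
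\end{proof}

A sequence of closed points $t_i$ of an irreducible variety $T$ is called \emph{generic} if every proper closed subset contains only finitely many terms. By noetherianity, any sequence in a scheme of finite type has a subsequence that is generic in its closure. We may shrink $T$, or replace it by a generically finite cover, at the cost of discarding finitely many terms and lifting the others. We do so freely in order to spread out data from the geometric generic fibre. The field $\overline{\CC(T)}$ is isomorphic to $\CC$, so the earlier results apply over it.

\begin{lem}\label{lem: generic}
Let $\cW\to T$ be a flat projective family of normal varieties, and let $t_i$ be a generic sequence whose fibres $W_i$ are $\QQ$-factorial and lie in $\cR(d,\eps)$. Then the geometric generic fibre $W$ is $\QQ$-factorial and lies in $\cR(d,\eps/4)$. A Cartier divisor on $\cW$ that is pseudo-effective on every $W_i$ is pseudo-effective on $W$.
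\end{lem}
\begin{proof}
Let $n$ be given by Theorem~\ref{thm: index} for the $W_i$. Spread out a Weil divisor on $W$ to a divisor $\cD$ on $\cW$. After shrinking $T$, the sheaf $\cO_\cW(n\cD)$ restricts to $\cO_{W_i}(n\cD|_{W_i})$, which is invertible. So it is invertible near $W_i$, hence on $W$. Thus $W$ is $\QQ$-factorial, and we may assume that $nK_{\cW/T}$ is Cartier.

We may also assume that there is a resolution $p\colon\cV\to\cW$, smooth over $T$, that restricts to resolutions $V_i\to W_i$. Rational connectedness is invariant under smooth deformation, so $W$ is rationally connected. Let $H$ and $H'$ be relatively very ample on $\cW$ and $\cV$, and put $M=K_{\cV/T}+(d+1)H'$. By Nadel vanishing and regularity,
\begin{equation}\label{eq: generation}
\cJ(\Theta)\otimes\cO_{V_i}(M+Q)\ \text{ is globally generated}
\end{equation}
whenever $Q$ is a Cartier divisor and $\Theta\geq 0$ is an $\RR$-divisor on $V_i$ with $H'+Q-\Theta$ ample.

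Let $D$ be a Cartier divisor that is pseudo-effective on every $W_i$. Taking $Q=mp^*D$ and $\Theta\equiv Q+H'/2$, we see that $M+mp^*D$ has a section on $V_i$ for all $i$ and all $m\geq 1$. By semicontinuity it has a section on the generic fibre. Hence $D$ is pseudo-effective on $W$.

To construct boundaries on $W$, fix $a$ such that $(a-1)H+K_{\cW/T}$ is relatively ample and $ap^*H\sim M+F$, where $F\geq 0$ contains no fibre. Let $m$ be a positive multiple of $n$, and let $\mathfrak b_{m,i}$ be the base ideal of $|aH-mK_{W_i}|$. Choose an $\frac{\eps}{2}$-lc pair $(W_i,\Delta_i)$ with $K_{W_i}+\Delta_i\equiv\lambda H$, where $\lambda\leq 1$ is so small that $H'-m\lambda p^*H$ is ample on $V_i$. Apply \eqref{eq: generation} with $Q=-mp^*K_{W_i}$ and $\Theta=mp^*\Delta_i$. Subadditivity gives $v(\cJ(\Theta))\leq v(\Theta)$, so
\[
v(\mathfrak b_{m,i})\leq mv(\Delta_i)+v(F|_{V_i}).
\]
As $M$ is globally generated on $V_i$, the divisor $F|_{V_i}$ is at most the pullback of a member of $|aH|$. By Theorem~\ref{thm: birkar}~(i), $t\,v(F|_{V_i})\leq A_{W_i,\Delta_i}(v)$ with $t>0$ independent of $i$ and $m$. For $m\geq 2/t$ and every prime divisor $E$ over $W_i$, we obtain
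\[
A_{W_i}(E)-\tfrac1m\ord_E(\mathfrak b_{m,i})\geq\tfrac12A_{W_i,\Delta_i}(E)\geq\eps/4.
\]

Now fix a large $m$. The base ideal of $|aH-mK_W|$ and a log resolution of it spread out over a dense open subset of $T$, compatibly with restriction to fibres. This subset contains some $t_i$, so the same inequality holds on $W$. Thus $(W,G/m)$ is $\frac{\eps}{4}$-lc for general $G\in|aH-mK_W|$. Since $K_W+G/m\equiv aH/m$ tends to $0$, we conclude that $W\in\cR(d,\eps/4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: R}]
We use induction on $d$. The cases $d\leq 1$ are clear. If the theorem fails in dimension $d\geq 2$, there are $X_i\in\cR(d,\eps)$ and ample $L_i$ such that $(X_i,L_i)$ is not $i$-bounded. We will show that a subsequence is $r$-bounded for a fixed $r$, which is a contradiction.

\medskip
\noindent\emph{Step 1. A nef model of the generic fibre.}
Apply Lemma~\ref{lem: reduction} to get $W_i$, divisors $D_{ij}$ and coefficients $c_{ij}$. The varieties $W_i$ and the divisors $D_{ij}$ have bounded degrees. After passing to a subsequence, $k$ is constant, and they are the fibres of a family $\cW\to T$ with divisors $\cD_1,\dots,\cD_k$ over a generic sequence $t_i$. By Lemma~\ref{lem: generic}, the geometric generic fibre $W$ is $\QQ$-factorial and lies in $\cR(d,\eps/4)$. After rescaling, we may assume that the $\cD_j$ are Cartier. They are pseudo-effective on $W$.

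Apply Proposition~\ref{prop: polytope} to the cone generated by the $\cD_j|_W$, and pull the decomposition back to the space $\RR_{\geq 0}^k$ of coefficients. After passing to a subsequence, all the vectors $(c_{ij})_j$ lie in one of the resulting rational polyhedral cones, and they are positive combinations of the same integral generators. So there are Cartier divisors $N_1,\dots,N_l$ on $\cW$, with a common $\QQ$-factorial nef model $W\dashrightarrow Y$, such that
\[
\sum_jc_{ij}D_{ij}=\sum_{b=1}^la_{ib}N_b|_{W_i},\qquad a_{ib}>0.
\]
After rescaling again, the transforms $N_{b,Y}$ are Cartier.

\medskip
\noindent\emph{Step 2. Specialization.}
Spread out $Y$ to a flat projective family $\cY\to T$ of normal varieties, together with a common resolution of $W$ and $Y$. After shrinking $T$, we get birational contractions $W_i\dashrightarrow Y_i$. The transform $N_{ib}$ of $N_b|_{W_i}$ is the restriction of a Cartier divisor $N_{b,\cY}$, and $e_{Y_i}(v;N_b|_{W_i})\geq 0$ for all $v$. Since $Y$ is $\QQ$-factorial, we may also assume that $K_{Y_i}$ and the transform of an ample divisor on $W_i$ are $\QQ$-Cartier. By Lemma~\ref{lem: closure}~(ii), $Y_i\in\cR(d,\eps)$.

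We claim that $N_{ib}$ is nef for $i\gg 0$. Choose a relatively very ample divisor $H$ on $\cY$ with every $H-N_{b,\cY}$ relatively ample, and let $r_2$ be as in Lemma~\ref{lem: nef test}. The subvarieties of the fibres of degree at most $r_2$ are parametrized by an open subscheme of finite type in the relative Hilbert scheme. Shrink $T$ so that each of its irreducible components dominates $T$. Then every such subvariety $S\subset Y_i$ is a flat specialization of a subvariety of a base change of $Y$. On the latter, $N_{b,\cY}+\lambda H$ is ample for every rational $\lambda>0$. By upper semicontinuity of $h^0$, it is big on $S$. So $N_{ib}$ is pseudo-effective on $S$, and Lemma~\ref{lem: nef test} proves the claim.

\medskip
\noindent\emph{Step 3. Descent to $X_i$.}
Both $Y_i$ and $X_i$ are now nef models of $\sum_jc_{ij}D_{ij}$. By Lemma~\ref{lem: nef model}~(i), the classes $\sum_ba_{ib}N_{ib}$ and $L_i$ have the same pullback to a common resolution. As $L_i$ is ample, the rigidity lemma shows that $\pi_i\colon Y_i\to X_i$ is a morphism, with
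\[
\pi_i^*L_i\equiv\sum_ba_{ib}N_{ib}.
\]
Hence each $N_{ib}$ is numerically trivial over $X_i$, and $\sum_bN_{ib}$ is big. By Lemma~\ref{lem: big}, there is a klt pair $(Y_i,\Gamma_i)$ with $K_{Y_i}+\Gamma_i\sim_\RR\eta_i\sum_bN_{ib}$ and $0<\eta_i<1$. The base point free theorem over $X_i$ gives nef Cartier divisors $N'_{ib}$ on $X_i$ with $N_{ib}\sim\pi_i^*N'_{ib}$. Thus $L_i\equiv\sum_ba_{ib}N'_{ib}$.

The Cartier divisor $M_i=\sum_bN'_{ib}$ is ample, because $M_i-cL_i$ is nef for small $c>0$. Its volume $M_i^d=(\sum_bN_{b,\cY})^d\cdot Y_i$ does not depend on $i$. The pair $(X_i,\pi_{i*}\Gamma_i)$ is klt, with log canonical class $\eta_iM_i$. By effective base point freeness (\cite{Kol93}), followed by Kawamata--Viehweg vanishing and \cite[Example~1.8.22]{Laz04}, $mM_i$ is very ample for some $m\geq 2$ depending only on $d$. Each $mM_i-N'_{ib}$ is ample. So $(X_i,L_i)$ is $r$-bounded with $r=\max\{l,m^dM_i^d\}$, which is independent of $i$.
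\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
For every ample $\RR$-divisor $H$, the divisor $H-(K_X+B+\bfM_X)$ is ample. Lemma~\ref{lem: perturb} therefore shows that $X\in\cR(d,\eps)$, and Theorem~\ref{thm: R} applies.
\end{proof}

\section{Applications}\label{sec: applications}

\subsection{Indices and topology}
The Cartier index and the homeomorphism type can change under a small modification. Theorem~\ref{thm: main} bounds both.

\begin{cor}\label{cor: index}
Fix $d\geq 2$ and $\eps$, and consider the generalized pairs $(X,B+\bfM)$ of Theorem~\ref{thm: main}.
\begin{enumerate}
\item There is $n=n(d,\eps)$ such that $nD$ is Cartier for every $\QQ$-Cartier Weil divisor $D$ on $X$.
\item The varieties $X$ have only finitely many homeomorphism types.
\item For fixed $\delta>0$, the couples $(X,\operatorname{Supp}B)$ for which the nonzero coefficients of $B$ are at least $\delta$ are log bounded.
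\end{enumerate}
Moreover, the minimal log discrepancies of rationally connected klt varieties of dimension $d$ with nef anticanonical divisor can accumulate only at $0$.
\end{cor}
\begin{proof}
Part (i) follows from Theorems~\ref{thm: main} and~\ref{thm: index}. Part (ii) holds for every bounded family, by generic topological triviality. For (iii), take $H$ as in Theorem~\ref{thm: main}. Since $\bfM_X\cdot H^{d-1}\geq 0$, adjunction to a general curve section gives
\[
B\cdot H^{d-1}\leq-K_X\cdot H^{d-1}\leq(d-1)r+2.
\]
Finally, a minimal log discrepancy as in the last assertion that is at least $\eps$ lies in the finite set $\frac1n\ZZ\cap[\eps,2]$, by (i).
\end{proof}

\subsection{Generalized complements of bounded index}
The Calabi--Yau generalized pair constructed in \cite[Theorem~5.2]{HL21} has rational coefficients, with no control on the denominators. In the rationally connected case we can control the denominators and the singularities at the same time.

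\begin{thm}\label{thm: complements}
There is $n=n(d,\eps)$ such that every $X\in\cR(d,\eps)$ carries an $\eps$-lc generalized pair $(X,B'+\bfM')$ with $K_X+B'+\bfM'_X=0$, where $nB'$ is integral and $n\bfM'$ is a Cartier b-divisor. In particular, $\cR(d,\eps)$ is exactly the set of varieties in Theorem~\ref{thm: main}.
\end{thm}
\begin{proof}
The case $d\leq 1$ is clear. By Lemma~\ref{lem: closure}~(i), we may assume that $X$ is $\QQ$-factorial. The divisor $-K_X$ is pseudo-effective, so it has a $\QQ$-factorial nef model $Y$ by Proposition~\ref{prop: polytope}. By Lemma~\ref{lem: closure}~(ii), $Y\in\cR(d,\eps)$. Hence $Y$ is $\eps$-lc, and $nK_Y$ is Cartier for some $n=n(d,\eps)$, by Theorems~\ref{thm: R} and~\ref{thm: index}.

Let $\bfM'$ be the Cartier closure of $-K_Y$, and put $B'=-K_X-\bfM'_X$. Then $nB'$ is integral, and $B'\geq 0$ because $Y$ is a nef model of $-K_X$. The log discrepancies of $(X,B'+\bfM')$ are those of $Y$.
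\end{proof}

Let $X$ be as in Theorem~\ref{thm: main}, and let $X\to Z$ be a contraction of Fano type. By Lemma~\ref{lem: closure}, $Z\in\cR(\dim Z,\delta)$ with $\delta=\delta(d,\eps)$. So these images also form a bounded family, and they carry $\delta$-lc Calabi--Yau generalized pairs of bounded index.

\end{document}
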